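\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Au}{\mathcal{A}}
\newcommand{\act}{\mathbb{A}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{Extremal Lagrangian tori and Aubry sets in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
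\maketitle

\begin{abstract}
We compute the Cieliebak--Mohnke Lagrangian capacity on a $C^2$-open set of convex domains in $\C^n$, for every $n\geq2$. These domains are close to toric ones but need not have any symmetry. The capacity is a critical value in the sense of Ma\~n\'e. It equals the cube capacity, and the $k$-th Gutt--Hutchings capacity is $k$ times this value up to a bounded error. The boundary points whose neighborhoods cannot be removed without lowering the Lagrangian capacity form precisely the Aubry set, so every extremal Lagrangian torus contains that set. It follows that the boundary rigidity of extremal tori, known for balls and ellipsoids, is false for convex domains. On open sets of domains arbitrarily close to the ball, an extremal torus touches the boundary along a single closed characteristic. In dimension four this is the generic behavior in our class. On the other hand, a monotone KAM torus in the boundary is the unique extremal torus.
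\end{abstract}
\tableofcontents
\parskip=4pt

\section{Introduction and statements of results}
\subsection{Introduction}
Let $n\geq2$ and equip $\C^n$ with its standard Liouville form $\lambda$. Away from the coordinate hyperplanes we use the action-angle coordinates
\[z_j=\sqrt{p_j/\pi}\,e^{2\pi iq_j},\qquad (q,p)\in\T^n\times\R^n_{>0},\qquad \T=\R/\Z,\]
in which $\lambda=p\cdot dq$. We put $\one=(1,\dots,1)$.

In this paper a \emph{convex domain} is a compact convex set $K\subset\C^n$ that has the origin in its interior and has smooth boundary of positive curvature. We write $K=\{F\leq1\}$, where $F$ is homogeneous of degree two in $z$, hence of degree one in $p$. The $C^r$-topology on convex domains is the $C^r$-topology on the restrictions of $F$ to the unit sphere.

\begin{definition}[Cieliebak--Mohnke \cite{CM}]
For a Lagrangian torus $L\subset\C^n$, let $A_{\min}(L)$ be the infimum of the positive symplectic areas of disks in $\C^n$ with boundary on $L$. The Lagrangian capacity $c_L(Y)$ of a subset $Y\subset\C^n$ is the supremum of $A_{\min}(L)$ over all Lagrangian tori $L\subset Y$. A torus attaining the supremum is called extremal.
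\end{definition}

Cieliebak and Mohnke computed $c_L$ for the ball and conjectured that its extremal tori lie in the boundary. Dimitroglou Rizell \cite{DR} proved this in dimension four. Faisal \cite{F} proved it in all dimensions, extended it to a class of four-dimensional toric domains, and gave non-convex counterexamples. Following work of Pereira \cite{Pe}, Faisal and Li \cite{FL} showed that the Lagrangian capacity of a convex or concave toric domain is its diagonal, and established boundary rigidity for all ellipsoids. Their computation rests on a comparison with the capacities $c_k$ of Gutt and Hutchings \cite{GH}, which we take over a field of characteristic zero.

\begin{theorem}[Faisal--Li {\cite[Theorem 10]{FL}}]\label{FLthm}
Every smooth star-shaped domain $K\subset\C^n$ satisfies $c_L(K)\leq c_k(K)/k$ for all $k\geq1$.
\end{theorem}

These computations in $\C^n$ all depend on a torus action, and they leave two questions. What does the Lagrangian capacity measure when there is no symmetry? Does convexity force extremal tori into the boundary? We answer the first question on an open set of convex domains, and the second in the negative.

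The answers come from Aubry--Mather theory. For a fiberwise convex hypersurface in a cotangent bundle, Ma\~n\'e's critical value is the level at which exact Lagrangian graphs begin to fit inside \cite{CIPP}. Paternain, Polterovich and Siburg \cite{PPS} showed that the Aubry set is then a non-removable intersection with the boundary. Their results are the model for ours. However, the tori competing for $c_L$ are not exact. They may cross the coordinate hyperplanes, and they may be homotopically trivial in $(\C^*)^n$, as the Chekanov torus is. The main work of this paper is to show that such tori do no better than graphs.

\subsection{Statements of results}
\begin{definition}
A \emph{model domain} is a toric domain $K_0=\{F_0(p)\leq1\}$, where $F_0$ is a smooth convex function on $\R^n_{\geq0}\setminus\{0\}$, homogeneous of degree one, with positive partial derivatives and with Hessian of rank $n-1$ at $\one$.
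\end{definition}
Model domains are convex domains. Every compact convex toric domain is a Hausdorff limit of model domains. Every ellipsoid is a $C^\infty$-limit of them, as one sees by adding a small multiple of $|p|$ to $F_0$. By rescaling we always assume $F_0(\one)=1$.

If $u:\T^n\to\R$ is smooth and $s\one+du>0$, then $\{p=s\one+du(q)\}$ is a monotone Lagrangian torus with $A_{\min}=s$. This suggests the following substitute for the diagonal of a toric domain:
\begin{equation}\label{Delta}
\Delta(K):=\Big(\inf_{u:\ \one+du>0}\ \max_{q\in\T^n}F\big(q,\one+du(q)\big)\Big)^{-1}.
\end{equation}
It is the supremum of the numbers $s$ for which such a graph lies in $K$. We also recall the cube capacity $c_P(K)$, the supremum of those $s$ for which the polydisk $\{p_1,\dots,p_n\leq s\}$ embeds symplectically into $K$ (see \cite{GH,GPR}).

\begin{theorem}\label{formula}
For every model domain $K_0$ there are a $C^2$-open neighborhood $\mathcal U$ of $K_0$ and a constant $C$ such that every $K\in\mathcal U$ satisfies
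\[c_P(K)=c_L(K)=\Delta(K)\qquad\text{and}\qquad 0\leq c_k(K)-k\,\Delta(K)\leq C\quad\text{for all }k\geq1.\]
\end{theorem}

In particular $c_L(K)=\lim c_k(K)/k$ on $\mathcal U$, an identity of the kind asked for in \cite{CHLS}. For the rest of the introduction we fix $K_0$ and $\mathcal U$.

Near the Clifford torus $\{p=\one\}$, the characteristic flow on $\partial K$ is the flow of a Tonelli Hamiltonian. Let $\Au(K)\subset\partial K$ be its Aubry set in the cohomology class $\Delta(K)\one$; see Section \ref{weakKAM}. This is a nonempty compact invariant set, and it is a Lipschitz graph over a subset of $\T^n$. The next theorem characterizes it without coordinates.

\begin{theorem}\label{aubry}
Let $K\in\mathcal U$. A point $x\in\partial K$ belongs to $\Au(K)$ if and only if
\[c_L(K\setminus U)<c_L(K)\quad\text{for every open neighborhood $U$ of $x$.}\]
In particular, every extremal Lagrangian torus in $K$ contains $\Au(K)$.
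\end{theorem}

Thus the position of extremal tori is governed by the boundary dynamics. At one extreme, the Aubry set is a whole torus.

\begin{corollary}\label{KAM}
There is $r>0$ with the following property. Let $K\in\mathcal U$, and suppose that $\partial K$ contains a smooth graph $\Gamma=\{p=s\one+du(q)\}\subset\{|p-\one|\leq r\}$ on which the characteristic flow preserves a probability measure of full support. Then $\Gamma$ is the only extremal Lagrangian torus in $K$.
\end{corollary}
\begin{proof}[Proof of Corollary \ref{KAM}]
Lemma \ref{recognition} below gives $s=\Delta(K)$ and $\Gamma\subset\Au(K)$. So $\Gamma$ is extremal by Theorem \ref{formula}. By Theorem \ref{aubry} every extremal torus contains $\Gamma$, and therefore equals it.
\end{proof}
This applies to every monotone KAM torus near the Clifford torus. At the other extreme, the Aubry set is a circle.

\begin{theorem}\label{failure}
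Let $\mathcal O$ be the set of $K\in\mathcal U$ for which $\Au(K)$ is a hyperbolic closed characteristic.
\begin{itemize}
\item[(1)] Every $K\in\mathcal O$ contains an extremal Lagrangian torus $L$ with $L\cap\partial K=\Au(K)$.
\item[(2)] In the $C^\infty$-topology, $\mathcal O$ is open and has $K_0$ in its closure.
\item[(3)] If $n=2$, then $\mathcal O$ is $C^\infty$-dense in $\mathcal U$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{nearball}
Every $C^\infty$-neighborhood of an ellipsoid in $\C^n$, in particular of the ball, contains a nonempty open set of convex domains each of which has an extremal Lagrangian torus meeting its boundary in just one circle.
\end{corollary}
\begin{proof}[Proof of Corollary \ref{nearball}]
The neighborhood contains a model domain. Apply (1) and (2) of Theorem \ref{failure} to it.
\end{proof}

\begin{remark}
Faisal and Li \cite[Section 1.2]{FL} prove that a torus of area $\inf_k c_k/k$ lies in the boundary whenever the domain is ``spectrally convex''. For $K\in\mathcal U$ that hypothesis reads $\inf_k(c_k-k\Delta)=0$. It must therefore fail on $\mathcal O$, so the error term in Theorem \ref{formula} cannot be improved to $o(1)$.
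\end{remark}

Theorem \ref{formula} is reminiscent of Viterbo's symplectic homogenization \cite{Vi}. The difference is that $c_k$ is detected by an $S^1$-equivariant family of loops whose dimension grows with $k$, and these loops have to cross the coordinate hyperplanes. We start from the family that computes $c_k$ for an ellipsoid. We then multiply each loop by a function, called a gauge, that steers it along orbits of Aubry sets between its visits to the hyperplanes. Each visit costs a small amount of action in steering, and saves a definite amount. The gauge depends on the loop and is found by a Borsuk--Ulam argument.

Section \ref{weakKAM} collects what we need from weak KAM theory, and Section \ref{clarke} contains the topological argument. Theorems \ref{formula}, \ref{aubry} and \ref{failure} are proved in Sections \ref{proofformula}, \ref{proofaubry} and \ref{prooffailure}.

\section{Weak KAM theory near the Clifford torus}\label{weakKAM}
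\subsection{An auxiliary Tonelli Hamiltonian}
Fix a model domain $K_0$. Throughout, $C$ and $\kappa$ denote large and small positive constants that depend only on $K_0$ and may change from line to line. Let $K=\{F\leq1\}$, and let $\varepsilon$ be the $C^2$-distance from $K$ to $K_0$, which we assume to be small.

Let $h$ be the $C^1$ function equal to $(s^2-1)/2$ for $s\in[\frac12,2]$ and affine on each side of this interval. Set
\[H=h(F),\qquad H_0=h(F_0),\qquad \rho^0=\nabla H_0(\one)\in\R^n_{>0}.\]
Then $K=\{H\leq0\}$ and $\rho^0\cdot\one=1$. As a function of $z$, $H$ is uniformly convex with Lipschitz gradient. As a function of $p$, $H_0$ is convex and has positive definite Hessian at $\one$. Hence
\begin{equation}\label{coercive}
H_0(p)\geq\rho^0\cdot(p-\one)+\kappa\sum_j(\sqrt{p_j}-1)^2\qquad\text{on }\R^n_{\geq0}.
\end{equation}

Write $B_s=\{|p-\one|\leq s\}$. Fix a small $r>0$ and a smooth function $G_0$ on $\R^n$, with Hessian between two positive constants, such that $G_0=H_0$ on $B_r$, $G_0\geq H_0$ on $B_{3r}$, and $G_0\geq1$ outside $B_{2r}$. To obtain $G_0$, extend $H_0|_{B_{3r}}$ convexly and add a large convex function vanishing on $B_r$. Fix also a cutoff function $\chi(p)\in[0,1]$ equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. Then
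\[G=G_0+\chi\,(H-H_0)\]
is a Tonelli Hamiltonian on $T^*\T^n$ with $\|G-G_0\|_{C^2}\leq C\varepsilon$. It equals $H$ on $\T^n\times B_r$. Moreover, $\{G\leq0\}\subset\T^n\times B_{2r}$ and $H\leq G$ on this set.

\subsection{Critical values and Aubry sets}
Mather's function is
\[\alpha(c)=\inf_{u\in C^\infty(\T^n)}\max_q G(q,c+du(q)),\qquad c\in\R^n.\]
It is convex and satisfies $|\alpha-G_0|\leq C\varepsilon$. So its subgradients at $c\in B_{r/2}$ lie within $C\sqrt\varepsilon$ of $\nabla H_0(c)$. In particular there is a unique number $\Delta$ with $\Delta\one\in B_r$ and
\[\alpha(\Delta\one)=0,\]
and $\Delta=1+O(\varepsilon)$. We shall see in Section \ref{conclusion} that $\Delta=\Delta(K)$.

A \emph{critical subsolution} in the class $c$ is a Lipschitz function $u$ with $G(q,c+du)\leq\alpha(c)$ almost everywhere. It is \emph{strict} near a point if the inequality holds there with $\alpha(c)$ replaced by a smaller constant. We use the following standard facts \cite{Ma91,Fa,FS,Be07a}.
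\begin{itemize}
\item Critical subsolutions of class $C^1$ exist. The Aubry set $\Au_c$ is the intersection of their graphs $\{p=c+du\}$ with the level $\{G=\alpha(c)\}$. It is a nonempty compact invariant Lipschitz graph over a subset of $\T^n$.
\item Some $C^1$ critical subsolution is strict near every point outside the projection of $\Au_c$. No critical subsolution is strict near a point of this projection.
\item There is a weak KAM solution $u_c$. This is a critical subsolution such that every point is the endpoint of a calibrated backward ray. It is differentiable on the projection of $\Au_c$, and $\Au_c\subset\{p=c+du_c\}$. Along an orbit $(Q,P)$ in $\Au_c$, the integral of $(P-c)\cdot dQ$ is the increment of $u_c(Q)$.
\end{itemize}
We define $\Au(K)=\Au_{\Delta\one}$. The following estimate is known; compare \cite{BKZ}.

\begin{lemma}\label{lipschitz}
The function $u_c$ is $C\sqrt\varepsilon$-semiconcave and $C\sqrt\varepsilon$-Lipschitz. In particular $|p-c|\leq C\sqrt\varepsilon$ on $\Au_c$, and $\Au(K)\subset\partial K$.
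\end{lemma}
\begin{proof}
The Lagrangian dual to $G$ has bounded second derivatives, and those involving $q$ are $O(\varepsilon)$. Let $\gamma:[-s,0]\to\T^n$ be calibrated with $\gamma(0)=q$. Comparison with the curves $\gamma(t)\pm(1+t/s)y$ gives
\[u_c(q+y)+u_c(q-y)-2u_c(q)\leq C(\varepsilon s+\varepsilon+1/s)|y|^2.\]
Take $s=\varepsilon^{-1/2}$. The Lipschitz constant of a periodic semiconcave function is bounded by a dimensional multiple of its semiconcavity constant.
\end{proof}

\begin{lemma}\label{recognition}
Let $u$ be Lipschitz with $(q,s\one+du(q))\in K\cap(\T^n\times B_r)$ almost everywhere. Let $\mathfrak m$ be a probability measure on $\partial K\cap(\T^n\times B_r)$ that is invariant under the flow of $H$ and satisfies
\[\int(p-s\one)\cdot\partial_pH\,d\mathfrak m=0.\]
Then $s=\Delta$ and $\operatorname{supp}\mathfrak m\subset\Au(K)$.
\end{lemma}
\begin{proof}
Mollifying $u$ gives $\alpha(s\one)\leq0$. For a $C^1$ function $u'$ and $(q,p)\in\operatorname{supp}\mathfrak m$, convexity gives
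\[G(q,s\one+du')\geq\partial_pH(q,p)\cdot(s\one+du'-p),\]
with equality only if $p=s\one+du'$. The right-hand side has $\mathfrak m$-integral zero. Hence $\alpha(s\one)\geq0$, so $s=\Delta$. If $u'$ is a critical subsolution, equality must hold on $\operatorname{supp}\mathfrak m$, which therefore lies in the graph of $s\one+du'$.
\end{proof}

\section{Clarke duality and gauged loops}\label{clarke}
\subsection{Capacities and the Fadell--Rabinowitz index}
Let $\mathsf e$ generate $H^2(BS^1;\mathbb Q)$. The index $\ind Z$ of an $S^1$-space is the supremum of the $k$ such that $\mathsf e^{k-1}\neq0$ in its equivariant \v Cech cohomology \cite{FR}. The index cannot decrease under equivariant maps and is subadditive for unions. A compact invariant subset has a neighborhood of the same index. A circle with a nontrivial action has index one.

For a loop $z$ let $A(z)=\int z^*\lambda$, and let $F^*$ be the Fenchel conjugate of $F$. Ekeland and Hofer \cite{EH} introduced the numbers
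\[s_k(K)=\inf\Big\{s:\ \ind\Big\{z\in H^1(\R/\Z,\C^n):\int z=0,\ A(z)=1,\ \int F^*(-i\dot z)<s\Big\}\geq k\Big\}.\]

\begin{theorem}[Matijevi\'c {\cite[Theorem A]{Mat}}]\label{Matthm}
For a convex domain $K$ one has $c_k(K)=s_k(K)$.
\end{theorem}
The proof in \cite{Mat} is written over $\Z/2$, and it is noted there that the theorem holds over any field. We only use $c_k\leq s_k$ in characteristic zero. This also follows from the equality of $c_k$ with the Ekeland--Hofer capacities \cite{GR} and Sikorav's inequality between the latter and $s_k$ \cite{Si}.

From now on loops have period $T$, and $S^1=\R/T\Z$ acts on them by translation. We write $x=\sum_{l\in\Z}\hat x(l)e^{2\pi ilt/T}$, so that $A(x)=\pi\sum l|\hat x(l)|^2$. The support function of $K$ is $2\sqrt{F^*}$. Put
\[\ell(z)=2\int_0^T\sqrt{F^*(-i\dot z)}\,dt,\qquad \act(x)=A(x)-\int_0^TH(x)\,dt.\]

\begin{lemma}\label{reparam}
Suppose a compact $S^1$-space of index at least $k$ maps equivariantly and continuously to the set of $H^1$ loops with $\ell(z)=2\Theta$ and $A(z)\geq\Theta$, where $\Theta>0$. Then $c_k(K)\leq\Theta$.
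\end{lemma}
\begin{proof}
Passing to Fej\'er means, at the cost of an arbitrarily small error in $\ell$ and $A$, we may assume that the map is continuous into $C^\infty$. For small $\nu>0$ let $g=(F^*(-i\dot z)+\nu)^{1/2}$. Introduce a new time $s(t)$ by $\dot s=Tg/\int g$ and $\int_0^T(s(t)-t)\,dt=0$. This reparametrization is continuous and equivariant. After rescaling the period to one, the new loop has $\int F^*(-i\dot z)\leq(\int g)^2$, which is as close as we like to $\Theta^2$. Subtract the mean, rescale to $A=1$, and apply Theorem \ref{Matthm}.
\end{proof}

Let $\mathcal M$ be the set of $x\in H^{1/2}$ for which $-i\dot x-\nabla H(x)$ has only positive frequencies. Every trigonometric polynomial $x^+$ with positive frequencies is the positive part of a unique $x\in\mathcal M$. Indeed, $\act$ is strictly concave and coercive in the directions of nonpositive frequency, and $x$ is the maximizer. Since $\nabla H$ is Lipschitz and strongly monotone, $x^+\mapsto x$ is continuous into $L^2$. It is also equivariant.

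For $x\in\mathcal M$ let $z_x$ be the loop of mean zero with $-i\dot z_x=\nabla H(x)$. The map $x\mapsto z_x$ is continuous from $L^2$ to $H^1$, and $\ell(z_x)$ is comparable to $\|x\|_{L^1}$. We claim that
\begin{equation}\label{duality}
\ell(z_x)-A(z_x)\leq\act(x);
\end{equation}
compare \cite{AK}. As $H\leq0$ on $K$, the support function of $K$ is at most $H^*$. Therefore
\[\ell(z_x)\leq\int\big(\langle x,-i\dot z_x\rangle-H(x)\big)=\act(x)+A(z_x)-A(x-z_x).\]
The loop $x-z_x$ has no negative frequencies, so $A(x-z_x)\geq0$ and the claim follows.

\subsection{Loops with a self-consistent gauge}
For $v\in\Z^n_{>0}$ set
\[E_v=\{\xi\in L^2:\hat\xi_j(l)=0\text{ for }l>v_j\}.\]
Let $\mathcal G$ be the set of pairs $g=(\mu,c)$, where $\mu$ is a loop in $\C^n$ whose supremum and Lipschitz constant are at most a fixed $\Lambda$, and $c$ lies in a fixed closed ball in $\R^n$. With the uniform topology, $\mathcal G$ is a compact convex $S^1$-space. Products and exponentials of vectors are taken componentwise.

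\begin{proposition}\label{gauge}
Let $k=v_1+\dots+v_n$, and let $\mathcal T:L^2\times\mathcal G\to\mathcal G$ be continuous and equivariant. Let $Y\subset L^2\times\mathcal G$ be an open invariant set whose compact invariant subsets have index at most one. Suppose $\Theta>0$ is such that
\[\act(x)\leq\Theta\quad\text{whenever}\quad(x,g)\notin Y,\quad x\in H^{1/2},\quad e^{-\mu}x\in E_v,\quad\mathcal T(x,g)=g.\]
Then $c_{k-1}(K)\leq\Theta$.
\end{proposition}
\begin{proof}
Fix $\Theta'>\Theta$. Let $\mathsf F_N$ be the Fej\'er mean of degree $N$, acting trivially on $c$. It maps $\mathcal G$ to the finite-dimensional convex set $\mathcal G_N\subset\mathcal G$ on which $\mu$ has degree at most $N$. For large $N$, the components of $\gamma_\mu=\mathsf F_N(e^\mu)$ are bounded away from zero and Lipschitz, uniformly in $\mu$ and $N$.

\textbf{Step 1: approximate solutions.} Multiplication by $\gamma_\mu$ embeds $E_v$ as a closed subspace of $E_{v+N\one}$. Its codimension is $nN$, because this is so at $\mu=0$ and the Fredholm index is constant. The quotients form an equivariant complex vector bundle over $\mathcal G_N$. At $\mu=0$ all its weights are nonzero, and $\mathcal G_N$ is equivariantly contractible. So its Euler class is a nonzero multiple of $\mathsf e^{nN}$.

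Let $U_N$ be the space of loops $x^+$ whose $j$-th component has frequencies in $[1,v_j+N]$. Its complex dimension is $k+nN$. Denoting by $x\in\mathcal M$ the loop with positive part $x^+$, let $Z_N\subset U_N\times\mathcal G_N$ be the solution set of
\begin{equation}\label{approx}
x\in\gamma_\mu E_v,\qquad g=\mathsf F_N\mathcal T(x,g),\qquad\ell(z_x)=2\Theta'.
\end{equation}

\textbf{Step 2: $\ind Z_N\geq k$.} Let $\mathbb S$ be the unit sphere of $U_N$, and write $x^+=s\omega$ with $\omega\in\mathbb S$. Choose $s_0<s_1$ such that $\ell(z_x)<2\Theta'$ for $s\leq s_0$ and $\ell(z_x)>2\Theta'$ for $s\geq s_1$. Let $\mathbb D'$ be a large invariant ball, in the linear span of $\mathcal G_N$, that contains $\mathcal G_N$ in its interior. Extend $\gamma_\mu$ and $\mathcal T$ to $\mathbb D'$ using the nearest point projection to $\mathcal G_N$, and set $\mathbb D=[s_0,s_1]\times\mathbb D'$.

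On $\mathbb S\times\partial\mathbb D$, the map $(\ell(z_x)-2\Theta',\,g-\mathsf F_N\mathcal T)$ is linearly homotopic, through equivariant maps without zeros, to $(s-\frac{s_0+s_1}2,\,g)$. Its relative Euler class is thus the Thom class $\mathsf t\in H^*_{S^1}(\mathbb S\times\mathbb D,\mathbb S\times\partial\mathbb D)$. By the Thom isomorphism, $\mathsf e^{k+nN-1}\mathsf t\neq0$.

The class $\mathsf e^{nN}$ vanishes on the open set where the first condition in \eqref{approx} fails. The class $\mathsf t$ vanishes on the open set where one of the other two fails. If $\mathsf e^{k-1}$ vanished on $Z_N$, it would vanish on a neighborhood of $Z_N$. These three open sets would cover $\mathbb S\times\mathbb D$, and the product of the three classes would be zero. Hence $\ind Z_N\geq k$, and by subadditivity $\ind(Z_N\setminus Y)\geq k-1$.

\textbf{Step 3: passing to the limit.} In this step constants may depend on all the data except $N$. On $Z_N$ the norm $\|x\|_{L^1}$ is bounded. The equation defining $\mathcal M$ then gives $|\hat x(l)|\leq C/|l|$ for $l<0$.

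For $l>v_j$, write $x=\gamma_\mu\xi$ with $\xi\in E_v$. Subtracting from $\gamma_\mu$ a trigonometric polynomial of degree less than $l-v_j$ does not change $\hat x_j(l)$. Jackson's approximation theorem for Lipschitz functions therefore gives $|\hat x_j(l)|\leq C/(l-v_j)$. So the loops $x$ lie in a compact subset of $L^2$ independent of $N$.

Let $(x,g)$ be a limit of points of $Z_N\setminus Y$ as $N\to\infty$. Then $(x,g)\notin Y$, $\xi=e^{-\mu}x\in E_v$ and $\mathcal T(x,g)=g$. The equation defining $\mathcal M$ persists, so the negative part of $x$ lies in $H^1$. For $l>v_j$ we have
\[|\hat x_j(l)|^2\leq C\sum_{l'\geq l-v_j}|\widehat{e^{\mu_j}}(l')|^2,\]
and $e^\mu\in H^1$. It follows that $x\in H^{1/2}$. The hypothesis and \eqref{duality} now give $A(z_x)\geq2\Theta'-\Theta>\Theta'$.

Consequently $A(z_x)\geq\Theta'$ on all of $Z_N\setminus Y$ once $N$ is large. Lemma \ref{reparam} yields $c_{k-1}(K)\leq\Theta'$, and $\Theta'>\Theta$ was arbitrary.
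\end{proof}

\section{Proof of Theorem \ref{formula}}\label{proofformula}
We apply Proposition \ref{gauge} to show that $c_k(K)\leq k\Delta+C$. We will choose a large number $M$, then a small number $\tau$, and then a small number $\delta$, all depending only on $K_0$. We assume
\[\varepsilon<\delta^4,\qquad T\geq\delta^{-2};\]
the first condition defines $\mathcal U$. Until these choices are made, the constants $C$ and $\kappa$ are independent of $M,\tau,\delta,\varepsilon,T$. Constants written $C_*$ may also depend on $M$ and $\tau$, but not on $\delta,\varepsilon,T$.

Choose a subgradient $\rho$ of $\alpha$ at $\Delta\one$ and set
\[v_j=\lfloor T\rho_j\rfloor,\qquad k=v_1+\dots+v_n,\qquad\bar\rho=v/T.\]
Then $|\bar\rho-\rho^0|\leq C\delta^2$. The ball in the definition of $\mathcal G$ will be $B_\delta$.

\subsection{Preparing the reference orbits}
Orbits in $\Au_c$ cannot in general be chosen continuously in $c$. Instead we follow finitely many orbits one after another, at switching times that vary continuously. This is in the spirit of Bangert's homotopy \cite{Ba80}.

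Triangulate a cube circumscribed about $B_\delta$ into simplices of diameter at most $1/T$. Number the vertices $c_1,c_2,\dots$, and let $\beta_i(c)$ be the barycentric coordinates. For each $i$ choose an orbit $(Q_i,P_i)$ in $\Au_{c_i}$, and put $V_i=\dot Q_i$. By Lemma \ref{lipschitz}, for every interval $I$,
\begin{equation}\label{reference}
|P_i-c_i|+|V_i-\nabla H_0(c_i)|+|\dot P_i|+\Big|\int_I(P_i-c_i)\cdot V_i\Big|\leq C\delta^2,\qquad H(Q_i,P_i)=\alpha(c_i).
\end{equation}

Let $s_i(c)=(T+1)\sum_{l\leq i}\beta_l(c)$. For $\sigma\in[0,T]$ let $\chi_i(\sigma,c)$ be the length of $[\sigma,\sigma+1]\cap[s_{i-1}(c),s_i(c)]$. These functions form a continuous partition of unity, with $\sum_i|\partial_\sigma\chi_i|\leq2$, and $\chi_i\neq0$ implies $|c-c_i|\leq1/T$. Fix $c$. After deleting from $[0,T]$ at most $n$ intervals of length at most one, a single $\chi_i$ equals $1$ on each remaining interval.

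For $y\in\T^n$ let $f(y)=(|\sin\pi y_1|,\dots,|\sin\pi y_n|)$. Define
\[\widehat P(\sigma,c)=\sum_i\chi_iP_i(\sigma),\qquad\widehat X(q,\sigma,c)=\sum_i\chi_i\Big(V_i(\sigma)+\delta^2f\big(q-Q_i(\sigma)\big)\Big).\]
The term involving $f$ pushes $q$ toward the reference orbit. Its useful feature is that each coordinate of a solution of $\dot y=\delta^2f(y)$ makes at most one turn.

\subsection{Constructing the gauge}
Given $x\in L^2$ and $(\mu,c)\in\mathcal G$, let
\[a=\sqrt\pi\,e^{-\mu-2\pi i\bar\rho t}x,\]
and let $a^\flat$ be the part of $a$ with frequencies $|l|\leq T/M$. We measure the local deviation of $a^\flat$ from a constant vector with unimodular entries by
\[E=\sum_j\Big((|a_j^\flat|-1)^2+|\dot a^\flat_j|^2+|\ddot a^\flat_j|^2\Big),\qquad\bar E(t)=\int_\R e^{-|s|}E(t-s)\,ds.\]
Note that $|\bar E'|\leq\bar E$. On $\{\bar E\leq3\tau\}$, the Sobolev inequality on a unit interval gives
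\begin{equation}\label{sobolev}
\big||a_j^\flat|-1\big|+|\dot a_j^\flat|\leq C\sqrt\tau.
\end{equation}
On this set we can therefore define the $\T^n$-valued functions
\[\theta=\frac{\arg a^\flat}{2\pi},\qquad q^\flat=\bar\rho t+\frac{\im\mu}{2\pi}+\theta.\]

Let $\zeta(t)$ equal $1$ where $\bar E\leq\tau$ and $0$ where $\bar E\geq2\tau$. Let $w(t)$ equal $0$ where $\bar E\leq2\tau$ and $1$ where $\bar E\geq3\tau$. In between, both are affine functions of $\bar E$. Their Lipschitz constants are at most $3$. Define a clock that is reset when the deviation is large:
\[\sigma(t)=\min_{s\geq0}\big(s+T(1-w(t-s))\big)\in[0,T].\]
On an interval $[t_0,t_1]$ where $w=0$, we have $\sigma(t)=\min(T,\sigma(t_0)+t-t_0)$. If $w=1$ somewhere, then $\sigma<T$ everywhere. Now put
\[P=\one+\zeta\big(\widehat P(\sigma,c)-\one\big),\qquad X=\nabla H_0(c)+\zeta\big(\widehat X(q^\flat,\sigma,c)-\nabla H_0(c)\big),\qquad\psi=\zeta\dot\theta.\]
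Since $w=0$ on the support of $\zeta$, \eqref{reference} and \eqref{sobolev} give
\begin{equation}\label{bounds}
|P-\one|+|\dot P|\leq C\delta,\qquad|X-\nabla H_0(c)|\leq C\delta^2,\qquad|\psi|\leq C\min(\sqrt\tau,|\dot a^\flat|).
\end{equation}

Denote means over a period by $\langle\cdot\rangle$. Let $D=\bar\rho+\langle\psi\rangle-\langle X\rangle$, and let $\varphi$ be the periodic function of mean zero with
\begin{equation}\label{phi}
\dot\varphi=X+D-\bar\rho-\psi.
\end{equation}
With $\operatorname{pr}$ the nearest point projection to $B_\delta$, define
\[\mathcal T(x,\mu,c)=\Big(\tfrac12\log P+2\pi i\varphi,\ \operatorname{pr}(c+D)\Big).\]
For $\Lambda=CT$ this is a continuous map $L^2\times\mathcal G\to\mathcal G$. Translating $x$ and $\mu$ in time translates $a$ and multiplies each component by a constant phase, and it simply translates $q^\flat$. So $\mathcal T$ is equivariant.

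Finally, let $Y=\{\max\bar E<3\tau\}$. On $Y$ the loop $e^{2\pi i\bar\rho_1t}a_1^\flat$ has no zeros, and by \eqref{sobolev} it has positive winding number $d$. The mean over $[0,T]$ of a lift of its argument is well defined modulo $2\pi$, and gives an equivariant map to a circle of weight $d$. Since $d$ is locally constant, compact invariant subsets of $Y$ have index at most one.

\subsection{Estimating the action}
\begin{proposition}\label{estimate}
For suitable $M,\tau,\delta$ the following holds. If $(x,\mu,c)\notin Y$, $x\in H^{1/2}$, $e^{-\mu}x\in E_v$ and $\mathcal T(x,\mu,c)=(\mu,c)$, then
\[\act(x)\leq k\Delta+C.\]
\end{proposition}

The proof takes up this subsection. By assumption,
\[x=\sqrt{P/\pi}\;e^{2\pi i(\bar\rho t+\varphi)}a,\]
and $a$ has no positive frequencies. Put $m_j=|a_j|^2$, so that the action coordinates of $x$ are $p=Pm$. Put also $\vartheta_j=\im(\bar a_j\dot a_j)/2\pi$. Because $a\in H^{1/2}$, this is a distribution that can be integrated against Lipschitz functions. The identities below involving $\vartheta$ follow by approximating $a$ in $H^{1/2}$ while keeping the other functions fixed. By \eqref{phi},
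\begin{equation}\label{split}
\act(x)=\int\big(p\cdot X-H(x)\big)+\int p\cdot D+\int P\cdot(\vartheta-m\psi).
\end{equation}

The action that is saved will be measured by
\[S_1=\sum_l|l||\hat a(l)|^2=-\int\one\cdot\vartheta,\qquad S_2=\int\sum_j(|a_j|-1)^2,\qquad S=S_1+S_2.\]
We write $\Err$ for any quantity bounded in absolute value by $C_*\delta S+C$. Parseval's identity gives
\begin{equation}\label{parseval}
\|a-a^\flat\|_{L^2}^2\leq MS_1,\qquad\|\dot a^\flat\|_{L^2}^2\leq CS_1/M,\qquad\int E\leq C_*S.
\end{equation}
On $\{\bar E\leq3\tau\}$ define $b$ by $a=e^{2\pi i\theta}(\one+b)$. Then
\begin{equation}\label{bdef}
b_j=e^{-2\pi i\theta_j}(a_j-a_j^\flat)+(|a_j^\flat|-1),\qquad\text{and so}\qquad\int_{\{\bar E\leq3\tau\}}|b|^2\leq C_*S.
\end{equation}

\begin{lemma}\label{regular}
There is a union $R$ of at most $C_*S$ disjoint intervals, on each of which $\zeta=1$, $\dot\sigma=1$, and a single $\chi_i(\sigma,c)$ equals $1$. Its complement $R^c$ satisfies
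\[\int_{R^c}(1+|a|^2)\leq C_*S.\]
\end{lemma}
\begin{proof}
Let $R'$ be the closed $1$-neighborhood of $\{\bar E\geq\tau\}$. It is nonempty because we are outside $Y$. On $R'$ we have $\bar E\geq\tau/3$, so $R'$ has measure at most $C_*S$. Its components have length at least two. Hence its complement consists of at most $C_*S$ intervals. On these $\zeta=1$ and $\dot\sigma=1$, since $w=1$ somewhere. From each of them delete the at most $n$ switching intervals, and call the result $R$. Then $R^c$ has measure at most $C_*S$. Finally, $|a|^2\leq2n+2\sum_j(|a_j|-1)^2$.
\end{proof}

\begin{lemma}\label{drift}
We have $T|D|\leq|\int\psi|\leq C_*S$. If $D\neq0$, then $\delta T\leq C_*S$.
\end{lemma}
\begin{proof}
Let $\vartheta_j^\flat=\im(\bar a_j^\flat\dot a_j^\flat)/2\pi$, so that $|\int\vartheta^\flat|\leq S_1$. On $R$ we have $\vartheta^\flat_j=|a^\flat_j|^2\psi_j$, and hence $|\psi-\vartheta^\flat|\leq CE$. On $R^c$ we have $|\psi|+|\vartheta^\flat|\leq C(1+E)$. Thus $|\int\psi|\leq C_*S$.

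Suppose $D\neq0$. Since $c=\operatorname{pr}(c+D)$, the vector $\nu=(c-\one)/\delta$ has length one and $D=|D|\nu$. By \eqref{bounds},
\[\langle X\rangle-\bar\rho=\nabla H_0(c)-\nabla H_0(\one)+O(\delta^2).\]
Uniform convexity of $H_0$ near $\one$ gives
\[|D|=\nu\cdot\langle\psi\rangle-\nu\cdot(\langle X\rangle-\bar\rho)\leq|\langle\psi\rangle|-\kappa\delta.\]
Both remaining assertions follow.
\end{proof}

On an interval of $R$ with index $i$, write $Q=Q_i(\sigma)$, $V=V_i(\sigma)$ and $y=q^\flat-Q$. There $P=P_i(\sigma)$ and $X=V+\delta^2f(y)$.

\begin{lemma}\label{turns}
We have $\delta^2\int_R|f(y)|\leq C_*S$.
\end{lemma}
\begin{proof}
On $R$, \eqref{phi} gives $\dot q^\flat=X+D$, so $\dot y=\delta^2f(y)+D$. If $D=0$, a lift of $y_j$ is nondecreasing and cannot cross an integer. Hence $\delta^2\int f_j(y)\leq1$ on each interval of $R$, and Lemma \ref{regular} applies. If $D\neq0$, use Lemma \ref{drift} and $|f|\leq\sqrt n$.
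\end{proof}

We now estimate the first and the last integral in \eqref{split}. Each contains a term linear in $b$, and these terms will cancel because the reference curves solve Hamilton's equations.

\begin{lemma}\label{first}
We have
\[\int\big(p\cdot X-H(x)\big)\leq\int c\cdot X-T\alpha(c)+\frac1{2\pi}\int_R\dot P\cdot\im b-\kappa S_2+\Err.\]
\end{lemma}
\begin{proof}
By \eqref{coercive}, \eqref{bounds} and $|H-H_0|\leq C\varepsilon|x|^2$, at all times
\begin{equation}\label{crude}
H(x)\geq\rho^0\cdot(p-\one)+\kappa\sum_j(|a_j|-1)^2-C\delta(1+|a|^2).
\end{equation}
We claim that on $R$
\begin{equation}\label{fine}
H(x)\geq\alpha(c_i)+V\cdot(p-P)-\frac{\dot P\cdot\im b}{2\pi}+\kappa\sum_j(|a_j|-1)^2-C\delta|b|^2-C\varepsilon|f(y)|.
\end{equation}
Fix $b_0>0$, depending only on $K_0$, such that $|b|\leq b_0$ implies $p\in B_r$.

If $|b|\geq b_0$, then $1+|a|^2\leq C|b|^2$. In this case \eqref{fine} follows from \eqref{crude}, because $\alpha(c_i)$, $V-\rho^0$, $P-\one$ and $\dot P$ are all $O(\delta)$.

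If $|b|\leq b_0$, the angle coordinates of $x$ are
\[Q+y+\frac{\im b}{2\pi}+O(|b|^2),\]
and $|p-P|\leq C|b|$. All first and second derivatives of $H$ involving $q$ are $O(\varepsilon)$ on $\T^n\times B_r$. Removing $y$ from the angle thus changes $H$ by at most $C\varepsilon|f(y)|$. Now expand at $(Q,P)$, where $H=\alpha(c_i)$, $\partial_pH=V$ and $\partial_qH=-\dot P$. Uniform convexity in $p$ gives \eqref{fine}.

It follows that on $R$ the quantity
\[\big(p\cdot X-H(x)\big)-\big(c\cdot X-\alpha(c)\big)-\frac{\dot P\cdot\im b}{2\pi}+\kappa\sum_j(|a_j|-1)^2\]
is at most
\[(P-c)\cdot V+\big(\alpha(c)-\alpha(c_i)\big)+\delta^2(p-c)\cdot f(y)+C\delta|b|^2+C\varepsilon|f(y)|.\]
Replacing $c$ by $c_i$ in the first two terms changes their integral over $R$ by at most $C$. After this replacement, \eqref{reference} bounds their integral by $C\delta^2$ on each interval of $R$. Next, $|p-c|\leq C(\delta+|b|+|b|^2)$ and $\varepsilon<\delta^4$, so the last three terms are at most
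\[C\delta\big(|b|^2+\delta^2|f(y)|\big).\]
By Lemmas \ref{regular} and \ref{turns} and by \eqref{bdef}, the total is $\Err$.

On $R^c$ we use $X=\rho^0+O(\delta)$ and $c\cdot X-\alpha(c)=1+O(\delta)$. By \eqref{crude},
\[p\cdot X-H(x)\leq c\cdot X-\alpha(c)-\kappa\sum_j(|a_j|-1)^2+C\delta(1+|a|^2).\]
The last term integrates to $\Err$ by Lemma \ref{regular}.
\end{proof}

\begin{lemma}\label{second}
We have
\[\int P\cdot(\vartheta-m\psi)=-S_1-\int m\cdot\psi-\frac1{2\pi}\int_R\dot P\cdot\im b+\Err.\]
\end{lemma}
\begin{proof}
It suffices to evaluate $\int(P-\one)\cdot(\vartheta-m\psi)$. The function $P-\one$ is supported in $\{\bar E\leq2\tau\}$, and there
\[\vartheta_j-m_j\psi_j=(1-\zeta)m_j\dot\theta_j+\frac{\im\dot b_j}{2\pi}+\frac{\im(\bar b_j\dot b_j)}{2\pi}.\]
The first summand vanishes on $R$, so it contributes $\Err$ by Lemma \ref{regular} and \eqref{bounds}. The second contributes $-\frac1{2\pi}\int\dot P\cdot\im b$ after integration by parts, and the part of this integral over $R^c$ is $\Err$.

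In the third summand we may replace $b$ by $\tilde b=(1-w)b$, which is defined on the whole circle. Use the norm
\[\|u\|_{1/2}^2=\|u\|_{L^2}^2+\sum_l|l||\hat u(l)|^2.\]
By interpolation between $L^2$ and $H^1$, multiplication by a Lipschitz function $g$ has norm at most $C(\|g\|_\infty+\|\dot g\|_\infty)$ for $\|\cdot\|_{1/2}$, independently of $T$. The functions $(1-w)e^{-2\pi i\theta_j}$ have Lipschitz constant at most $C$. Also $\|a-a^\flat\|^2_{1/2}\leq(M+1)S_1$, and the squared $H^1$-norm of $(1-w)(|a_j^\flat|-1)$ is at most $C\int E$. So \eqref{bdef} gives $\|\tilde b\|^2_{1/2}\leq C_*S$. Therefore
\[\Big|\int(P_j-1)\,\overline{\tilde b_j}\,\dot{\tilde b}_j\Big|\leq C\|(P_j-1)\tilde b_j\|_{1/2}\|\tilde b_j\|_{1/2}\leq C_*\delta S.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
Insert Lemmas \ref{first} and \ref{second} into \eqref{split}, and use $\int X=v+\int(\psi-D)$. The terms containing $\dot P$ cancel, and we obtain
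\begin{align*}
\act(x)\leq{}&c\cdot v-T\alpha(c)-\kappa S+\int(\one-m)\cdot(\psi-D)\\
&+(c-\one)\cdot\int(\psi-D)+\int(p-m)\cdot D+\Err.
\end{align*}
The two integrals in the second line are $\Err$. This follows from Lemma \ref{drift}, together with $|c-\one|\leq\delta$, $|p-m|\leq C\delta|m|$ and $\int|m|\leq C(T+S_2)$.

For the integral in the first line, note that
\[|1-m_j|\leq2\big||a_j|-1\big|+(|a_j|-1)^2,\qquad|D|\leq|\langle\psi\rangle|.\]
By \eqref{bounds} and \eqref{parseval}, this integral is at most
\[C\sqrt{S_2}\,\|\psi\|_{L^2}+CS_2\|\psi\|_{L^\infty}\leq C\big(M^{-1/2}+\sqrt\tau\big)S.\]
Choose $M$ and $\tau$ so that this is at most $\kappa S/2$. Then choose $\delta$ so that the part $C_*\delta S$ of $\Err$ is also at most $\kappa S/2$. We are left with
\[\act(x)\leq c\cdot v-T\alpha(c)+C.\]
Finally, $\rho$ is a subgradient of $\alpha$ at its zero $\Delta\one$, so $\alpha(c)\geq\rho\cdot(c-\Delta\one)$. As $c>0$ and $v\leq T\rho$,
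\[c\cdot v-T\alpha(c)\leq T\Delta\,\rho\cdot\one\leq(k+n)\Delta.\qedhere\]
\end{proof}

\subsection{Concluding the proof}\label{conclusion}
Propositions \ref{gauge} and \ref{estimate} give $c_{k-1}(K)\leq k\Delta+C$ for $k=\sum_j\lfloor T\rho_j\rfloor$ and every $T\geq\delta^{-2}$. As $T$ increases, this integer increases in steps of at most $n$. Since $c_k$ is nondecreasing in $k$, and $\delta$ is now fixed, we get
\begin{equation}\label{upper}
c_k(K)\leq k\Delta+C\qquad\text{for all }k\geq1.
\end{equation}
By Theorem \ref{FLthm}, $c_L(K)\leq\Delta$.

For the lower bounds, take $s<\Delta$ close to $\Delta$. The function $H$ is strictly increasing in each $p_j$ on $\T^n\times B_r$. So a mollification of $u_{\Delta\one}$ gives a smooth function $u$ with
\[H(q,s\one+du)<0,\qquad|u|+|du|\leq C\sqrt\varepsilon.\]
This shows $\Delta(K)\geq s$.

Let $\Phi$ be the time-one map of the Hamiltonian $-\chi(p)u(q)$ on $\C^n$. It changes $p$ by at most $C\sqrt\varepsilon$, and it equals $(q,p)\mapsto(q,p+du)$ for $p\in B_{r/2}$. Consider a point of the polydisk $\{p\leq s\one\}$. If $p\in B_{r/2}$, its image lies in $K$ by monotonicity of $H$. Otherwise $F_0(p)\leq1-\kappa$, and again its image lies in $K$. Hence $c_P(K)\geq s$.

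Both $\Delta(K)$ and $c_P(K)$ are at most $c_L(K)$, since a graph in the class $s\one$ and the corner torus of the polydisk both have $A_{\min}=s$. Thus
\[\Delta=\Delta(K)=c_P(K)=c_L(K).\]
The bounds on $c_k$ are \eqref{upper} and Theorem \ref{FLthm}. \qed

\section{Proof of Theorem \ref{aubry}}\label{proofaubry}
Suppose $x\in\Au(K)$, and let $U$ be a neighborhood of $x$. Add to $F$ a small nonnegative homogeneous function that is positive at $x$ and supported in a narrow cone about $x$. This gives $K'\in\mathcal U$ with $K\setminus U\subset K'\subset K$. Its auxiliary Hamiltonian satisfies $G'\geq G$ and $G'(x)>0$.

If $\Delta(K')=\Delta(K)$, a $C^1$ critical subsolution for $G'$ in the class $\Delta\one$ is also one for $G$. Its graph then passes through $x$, which contradicts $G'(x)>0$. So $\Delta(K')<\Delta(K)$, and Theorem \ref{formula} gives
\[c_L(K\setminus U)\leq c_L(K')<c_L(K).\]
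An extremal torus must therefore meet every such $U$. Being closed, it contains $x$.

Conversely, let $x\in\partial K\setminus\Au(K)$. Let $u'$ be a $C^1$ critical subsolution in the class $\Delta\one$ that is strict off the projection of $\Au(K)$. For small $\eta>0$, the critical subsolution $(1-\eta)u_{\Delta\one}+\eta u'$ has its graph in $\T^n\times B_{r/2}$. Its mollifications define tori $L_\nu\subset\T^n\times B_{r/2}$ with $A_{\min}(L_\nu)=\Delta$ and $\max_{L_\nu}H\leq o(1)$ as $\nu\to0$.

We claim that these tori avoid a fixed neighborhood of $x$. This is clear if $x\notin\T^n\times B_{r/2}$. Otherwise write $x=(q_0,p_0)$ and distinguish two cases.
\begin{itemize}
\item Suppose $q_0$ is not in the projection of $\Au(K)$. Then $H$ is bounded by a negative constant on the part of $L_\nu$ over a neighborhood of $q_0$, whereas $H(x)=0$.
\item Suppose $q_0$ is in that projection. The differential of the semiconcave function $u_{\Delta\one}$ is continuous at $q_0$ on its domain of definition, and it agrees with $du'$ at $q_0$. So over a small neighborhood of $q_0$, the tori $L_\nu$ stay close to the point of $\Au(K)$ above $q_0$. This point is different from $x$.
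\end{itemize}
Dilating $L_\nu$ by factors tending to one, we obtain tori in $K$ that avoid a fixed neighborhood $U$ of $x$ and whose areas tend to $\Delta$. Hence $c_L(K\setminus U)=c_L(K)$. \qed

\section{Proof of Theorem \ref{failure}}\label{prooffailure}
\subsection{Hyperbolic Aubry sets}
We use three results about a smooth Tonelli Hamiltonian on a closed manifold, with the cohomology class fixed.
\begin{itemize}
\item[(a)] If the Aubry set is a hyperbolic periodic orbit, there is a $C^\infty$ critical subsolution that is strict off its projection (Bernard \cite{Be07b}).
\item[(b)] If the Aubry set is a single periodic orbit, then the Aubry sets of nearby Hamiltonians and nearby classes lie near it. This is the upper semicontinuity of the Aubry set when there is only one static class (Bernard \cite{Be10}).
\item[(c)] Let $\gamma$ be a periodic orbit in the Aubry set. Subtract from the Hamiltonian a nonnegative potential that vanishes exactly on the projection of $\gamma$, with nondegenerate normal Hessian. Then $\gamma$ becomes hyperbolic in its energy level (Contreras--Iturriaga \cite[proof of Theorem D]{CI}).
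\end{itemize}

For $K\in\mathcal O$, let $u$ be given by (a), and let $L=\{p=\Delta\one+du\}$. Then $L\subset\{G\leq0\}\subset K$, and $L$ is extremal by Theorem \ref{formula}. It contains $\Au(K)$, and $H\leq G<0$ at its other points. This proves (1).

If $K'$ is close to $K\in\mathcal O$, then by (b) the set $\Au(K')$ lies in an isolating neighborhood of the hyperbolic orbit $\Au(K)$. Being nonempty and invariant, it is the continuation of that orbit. So $\mathcal O$ is open.

\begin{lemma}\label{isolate}
If $K\in\mathcal U$ and $\Au(K)$ contains a closed characteristic $\gamma$, then $K$ lies in the $C^\infty$-closure of $\mathcal O$.
\end{lemma}
\begin{proof}
The projection of $\gamma$ is an embedded circle in $\T^n$. Let $W\geq0$ be a smooth function on $\T^n$ that vanishes exactly on this circle, with nondegenerate normal Hessian. Let $\varpi(p)\geq0$ be smooth and homogeneous of degree zero, equal to $1$ on $B_r$ and to $0$ near the coordinate hyperplanes. For small $s>0$ consider the domain $K'\supset K$ defined by
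\[F'=\big(1-s\,\varpi(p)W(q)\big)F.\]
Then $\gamma$ is a closed characteristic of $\partial K'$, and $\int_\gamma(p-\Delta\one)\cdot dq=0$. Lemma \ref{recognition}, applied to $K'$ and the weak KAM solution $u_{\Delta\one}$ of $K$, gives $\Delta(K')=\Delta(K)$ and $\gamma\subset\Au(K')$. For $K'$ this subsolution is strict off the projection of $\gamma$. Hence $\Au(K')=\gamma$.

Near $\gamma$, the hypersurface $\partial K'$ is the zero level of $H-h\big((1-sW)^{-1}\big)$. By (c), $\gamma$ is hyperbolic.
\end{proof}

Adding a small linear function of $p$ to $F_0$, we can keep $F_0(\one)=1$ and make $\nabla F_0(\one)$ rational. The Clifford torus is then foliated by closed characteristics, and these lie in the Aubry set by Lemma \ref{recognition}. Lemma \ref{isolate} completes the proof of (2).

\subsection{Density in dimension four}
The next lemma is a form of a theorem of Mather \cite{Ma90} and Bangert \cite{Ba94}. We include the argument.

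\begin{lemma}\label{rational}
Let $n=2$ and $K\in\mathcal U$. There are classes $c$ arbitrarily close to $\Delta\one$ such that $\alpha(c)=0$ and $\Au_c$ contains a periodic orbit.
\end{lemma}
\begin{proof}
For $c$ near $\Delta\one$, the velocity on the projection of $\Au_c$ extends to a Lipschitz vector field on $\T^2$ close to $\rho^0$. Let $\omega(c)$ be the rotation number of its return map to the circle $\{q_1=0\}$. The subgradients of $\alpha$ at $c$ are the rotation vectors of the invariant measures on $\Au_c$ \cite{Ma91}, so they are all parallel to $(1,\omega(c))$. If $\omega(c)$ is rational, every orbit in $\Au_c$ is asymptotic to a periodic orbit, which also lies in $\Au_c$.

Suppose that $\omega$ is irrational along an arc of the convex curve $\{\alpha=0\}$. The normal direction of this arc is unique at each point, hence continuous, hence constant. So the arc is a segment. Take $c\neq c'$ on it, and an invariant measure on $\Au_c$. Its rotation vector is orthogonal to $c-c'$, so it is also minimizing for $c'$, and its support lies in $\Au_{c'}$.

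Let $u,u'$ be $C^1$ critical subsolutions for $c,c'$. The continuous closed form
\[\eta=(c-c')\cdot dq+d(u-u')\]
vanishes on the projected support. Consider a gap of this set in the circle $\{q_1=0\}$. The integral of $\eta$ over the gap equals its integral over each iterate of the gap. The iterates are disjoint, so their lengths tend to zero, and the integral vanishes. Hence $\eta$ has integral zero over the whole circle. Thus $c-c'$ is orthogonal to both $(0,1)$ and $(1,\omega)$, a contradiction.
\end{proof}

Let $n=2$ and $K\in\mathcal U$, and take $c$ as in Lemma \ref{rational}. Let $K_1$ be the image of $K$ under the diffeomorphism
\[(q,p)\longmapsto\big(q,\ p+\chi(p)(\Delta\one-c)\big).\]
This domain is $C^\infty$-close to $K$. Near the Clifford torus the diffeomorphism is a translation, hence symplectic. It carries the graph of $c+du_c$ to that of $\Delta\one+du_c$. It carries the periodic orbit to a closed characteristic $\gamma\subset\partial K_1$ with $\int_\gamma(p-\Delta\one)\cdot dq=0$. By Lemma \ref{recognition}, $\gamma\subset\Au(K_1)$. By Lemma \ref{isolate}, $K_1$ lies in the closure of $\mathcal O$. Letting $c\to\Delta\one$ proves (3). \qed

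Our proof of Theorem \ref{formula} needs the cost of steering to be smaller than the action saved, so it does not reach convex domains far from toric ones. The characterization in Theorem \ref{aubry}, however, makes sense for every domain.

\begin{question}
Let $K$ be any convex domain. Is the set of points $x\in\partial K$ such that $c_L(K\setminus U)<c_L(K)$ for all neighborhoods $U$ of $x$ always invariant under the characteristic flow? When is it nonempty?
\end{question}

\end{document}
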